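# The BBP transition of arbitrary rank for randomly rotated matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the fluctuations of the largest eigenvalues of $A_N+U_NB_NU_N^*$, where $U_N$ is Haar unitary or orthogonal. The deterministic matrices $A_N,B_N$ are bounded, with convergent spectral distributions, and a condition on atoms excludes hard edges. No regularity is required, and any number of outliers is allowed. The Airy process appears if and only if a condition of Lindeberg type holds. In general the limit belongs to a family indexed by the sequences with $\sum\alpha_j^3\le1$, which contains the Tracy–Widom, Baik–Ben Arous–Péché and Gaussian laws. One further family arises when outliers produced by the two matrices collide. The main tool is a three moment theorem for the spectra of randomly rotated matrices.

## 1 Introduction

### 1.1 The largest eigenvalues of a free sum

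Let $A_N,B_N$ be deterministic $N\times N$ matrices and let $U_N$ be Haar distributed. We write $\beta=2$ in the Hermitian and unitary case, and $\beta=1$ in the real symmetric and orthogonal case.

Free convolution describes the spectral distribution of $A_N+U_NB_NU_N^*$, and the subordination functions locate its outliers [BBCF17]. Cébron, Dahlqvist and Gabriel [CDG22] recovered these locations from freeness of type $B$, for perturbations of any rank. The transition found by Baik, Ben Arous and Péché [BBP05] is a finer statement: as an outlier detaches, the *fluctuations* of the largest eigenvalue pass from the Tracy–Widom law to a Gaussian law through a critical family. We determine these fluctuations under the following hypothesis alone.

**(A)** *The norms of $A_N,B_N$ are bounded, their spectral distributions converge to $\mu_1,\mu_2$, and*
$$\mu_1(\{\max\operatorname{supp}\mu_1\})+\mu_2(\{\max\operatorname{supp}\mu_2\})<1.$$

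Some condition on atoms is needed. Two projections whose ranks add up to $N$ produce a hard edge. If $A_N$ has finite rank, interlacing ties the eigenvalues to those of $B_N$, which are arbitrary.

We drop the index $N$ and write $\operatorname{tr}=\frac1N\operatorname{Tr}$ and $[x]_k=\sum_jx_j^k$. Let $a_1\ge a_2\ge\cdots$ and $b_1\ge b_2\ge\cdots$ be the eigenvalues of $A$ and $B$. For $g>0$, define $\omega_1>a_1$ and $\omega_2>b_1$ by
$$\operatorname{tr}(\omega_1-A)^{-1}=\operatorname{tr}(\omega_2-B)^{-1}=g.$$
From now on $g$ is the minimizer of $\omega_1+\omega_2-1/g$ (see Lemma 2.2). This function inverts the Cauchy transform of $\mu_A\boxplus\mu_B$, and its minimum $E$ is the right edge of that measure. The matrices
$$X=g^{-1}(\omega_1-A)^{-1}-1,\qquad Y=g^{-1}(\omega_2-B)^{-1}-1$$
are traceless and satisfy $\operatorname{tr}X^2\operatorname{tr}Y^2=1$. With $x_j,y_j$ their eigenvalues in decreasing order, put
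$$\sigma^2=\operatorname{tr}X^2,\quad s^3=\sigma^{-3}[x]_3+\sigma^3[y]_3,\quad p_j=\frac{x_j}{\sigma s},\quad q_j=\frac{\sigma y_j}{s},\quad T=\frac N{s^2}.\tag{1.1}$$
We shall see that $g$ and $\sigma$ are of order one, and that $N^{1/3}\lesssim s\lesssim N^{1/2}$. We rescale the eigenvalues $\lambda_1\ge\lambda_2\ge\cdots$ of $A+UBU^*$ as
$$\hat\lambda_k=g(\sigma+\sigma^{-1})\frac Ns(\lambda_k-E).$$

Spectra are viewed as nonincreasing sequences in $[-\infty,\infty]$, padded with $-\infty$. Their convergence in law means joint convergence of finitely many terms.

Let $\Gamma_k$ be a $k\times k$ GOE or GUE matrix with off-diagonal variance one. Let $\mathrm{Ai}_\beta$ be the Airy process, the limit of the spectrum of $k^{2/3}(\Gamma_k/\sqrt k-2)$.

**Theorem 1.1.** *Under (A), the following are equivalent.*

1. $\dfrac{(\omega_1-a_1)^{-3}+(\omega_2-b_1)^{-3}}{\sum_j(\omega_1-a_j)^{-3}+\sum_j(\omega_2-b_j)^{-3}}\longrightarrow0$.
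2. *$(\hat\lambda_k)$ converges to $\mathrm{Ai}_\beta$.*
3. *$(\lambda_k)$ converges to $\mathrm{Ai}_\beta$ after some deterministic increasing affine normalization.*

### 1.2 The limit laws

If $\Gamma_k/\sqrt k$ receives a perturbation of rank $r$ with eigenvalues $1-w_jk^{-1/3}$, the rescaled spectrum still converges [Péc06, BV16]. We denote this BBP limit by $\mathrm{Ai}_\beta(w_1,\dots,w_r)$. Parameters equal to $+\infty$ can be erased.

The set $\nabla=\{\alpha_1\ge\alpha_2\ge\dots\ge0:[\alpha]_3\le1\}$ is compact for coordinatewise convergence. The sequences with $[\alpha]_3=1$ and finitely many nonzero terms are dense in it. To such a sequence, with $k$ nonzero terms, we attach the matrix
$$M(\alpha)=\sqrt{[\alpha]_2}\,\Gamma_k-[\alpha]_2\operatorname{diag}(1/\alpha_j)-[\alpha]_1 .$$

**Theorem 1.2.** *The law of the spectrum of $M(\alpha)$ extends to a continuous map $\mathcal L_\beta$ on $\nabla$. If $\alpha$ has $r$ nonzero terms and $\gamma=1-[\alpha]_3>0$, then $\mathcal L_\beta(\alpha)$ is the law of*
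$$\gamma^{1/3}\mathrm{Ai}_\beta(w_1,\dots,w_r)-[\alpha]_1-\frac{[\alpha]_2^2}{4\gamma},\qquad w_j=\gamma^{1/3}\Big(\frac1{\alpha_j}-\frac{[\alpha]_2}{2\gamma}\Big).\tag{1.2}$$

Thus $\alpha=0$ gives the Airy process and $\alpha=(1,0,\dots)$ gives one Gaussian point. Every matrix $\Gamma_k+D$, with $D$ real diagonal, is an affine image of some $M(\alpha)$. So Theorem 1.2 also classifies the edge limits of arbitrary deformations of the GOE and the GUE.

For the second family, take finite positive sequences $p,q$ with $[p]_2=[q]_2=T$, and a rectangular matrix $Z$ of independent standard real or complex Gaussians. Set
$$M(p,q,\sigma)=-(\sigma+\sigma^{-1})\begin{pmatrix}\sigma^{-1}\big(T\operatorname{diag}(1/p_j)+[q]_1\big)&\sqrt T\,Z\\ \sqrt T\,Z^*&\sigma\big(T\operatorname{diag}(1/q_j)+[p]_1\big)\end{pmatrix}.$$

Let $\Omega$ consist of the quadruples $(p,q,T,\sigma)$, where $p,q$ are nonincreasing nonnegative sequences and $\sigma>0$, such that one of the following holds:

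- $T=\infty$ and $[p]_3+[q]_3\le1$;
- $[p]_2,[q]_2\le T<\infty$ and $[p]_3+[q]_3=1$.

The topology is coordinatewise. A point is *finite* if $p,q$ have finitely many nonzero terms and $[p]_2=[q]_2=T$. Appending many small equal terms shows that finite points are dense. We write $p\cup q$ for the two sequences merged. Our main result is the following.

**Theorem 1.3.** *The law of the spectrum of $M(p,q,\sigma)$ extends from the finite points to a continuous map $\mathcal M_\beta$ on $\Omega$. Under each of these laws, the largest point is almost surely finite. Moreover,*
$$\mathcal M_\beta(p,q,T,\sigma)=\mathcal L_\beta(p\cup q)\qquad\text{if }T=\infty,\text{ or }p=0,\text{ or }q=0.$$
*Under (A), every subsequence has a further subsequence along which the parameters (1.1) converge in $\Omega$. Along any such subsequence, $(\hat\lambda_k)$ converges to the value of $\mathcal M_\beta$ at the limit.*

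### 1.3 Related works

Ji and Park [JP21] proved the Tracy–Widom limit for $A+UBU^*$, under regularity assumptions on $A$ and $B$ which force a square-root edge. Their work builds on [BES20]. To our knowledge, the critical regime of this model was open even for one spike.

For Gaussian and Wigner matrices, regular deformations are treated in [CP16, LS15], separated outliers in [CDF09, BGM11], and one spike of growing multiplicity in [Péc06]. For $\beta=2$, deformations of the Airy process with finitely many or summable parameters appear in [BP08, AFM10, Dim24]. The recent approach through loop equations [BH26, GHW26] concerns regular points of the spectrum.

Our comparison is in the spirit of the four moment theorem [TV11], but it matches moments of *spectra* rather than of entries. The deformation with fixed power sums comes from the study of Vandermonde varieties [Kos89]. Random subordination functions go back to [PV00], and loop equations give estimates without logarithmic loss in [BMP22].

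### 1.4 Outlier eigenvalues

A first consequence is the BBP transition for free sums, with spikes in either matrix.

**Corollary 1.4.** *Assume (A) and the conditions of Theorem 1.1. Replace $r$ eigenvalues, each either of $A$ by $\omega_1-w_j/(g\sigma s)$ or of $B$ by $\omega_2-w_j\sigma/(gs)$, with $w_j\in\mathbb R$. In the normalization of the unperturbed model, the eigenvalues converge to $\mathrm{Ai}_\beta(w_1,\dots,w_r)$.*

Infinitely many parameters occur in simple examples. Let $a_j=-(j/N)^\vartheta$ with $1/3<\vartheta<1/2$. Let $B$ be a multiple of a projection of small proportional rank, tuned so that $\omega_1=0$. Then the scale is $N^{\vartheta-1}$, and the limit is $\mathcal L_\beta(\alpha)$ with $\alpha_j$ proportional to $j^{-\vartheta}$. Here $[\alpha]_3=1$ and $[\alpha]_2=\infty$.

We treat only the extreme eigenvalues of sums. Interior edges and general polynomials are not covered.

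### 1.5 Organization of the paper

Section 2 contains the deterministic analysis. In Section 3 we state a resolvent estimate, deduce the three moment theorem, and analyse the two models to which it reduces the problem. Section 4 proves the results above. The resolvent estimate is proved in Section 5 for unitary matrices and in Section 6 for orthogonal matrices.

## 2 Configurations and subordination

### 2.1 Configurations

**Definition 2.1.** Fix $\kappa\in(0,1)$. A *configuration* consists of $p,q\in\mathbb R^N$, $s>0$ and $\sigma\in[\kappa,1/\kappa]$. With $T=N/s^2$, $X=\sigma s\operatorname{diag}(p)$ and $Y=\sigma^{-1}s\operatorname{diag}(q)$, we require
$$1+X\ge\kappa,\quad1+Y\ge\kappa,\quad[p]_1=[q]_1=0,\quad[p]_2=[q]_2=T,\quad\tfrac12\le[p]_3+[q]_3\le2.$$
It is *normalized* if $[p]_3+[q]_3=1$. We set $\sigma_1=\sigma$, $\sigma_2=1/\sigma$ and
$$L_1=(1+X)^{-1},\quad L_2=U(1+Y)^{-1}U^*,\quad H=1-L_1-L_2,\quad\eta_0=\frac{s}{N(\sigma+\sigma^{-1})}.$$

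Implicit constants depend only on $\kappa$, and $N$ is always large. We now write $\hat\lambda_k$ for the eigenvalues of $H/\eta_0$.

**Lemma 2.2.** *Every configuration satisfies $s^3\gtrsim N$, $T\gtrsim1$ and $\sum_j(|p_j|^3+|q_j|^3)\lesssim1$. Limits of normalized configurations lie in $\Omega$. Under (A), the minimizer $g$ exists, it is unique and of order one, and (1.1) is a normalized configuration with $H=g(A+UBU^*-E)$.*

*Proof.* Expanding the right side gives
$$s^3([p]_3+[q]_3)=\sigma^{-3}\sum_j(1+x_j)(x_j-\sigma^2)^2+\sigma^3\sum_j(1+y_j)(y_j-\sigma^{-2})^2 .$$
All terms are nonnegative, and $1+x_j\ge\kappa$, so $s^3\gtrsim N$. Negative coordinates are $O(1/s)$, which bounds the absolute cubes. Also $[p]_3+[q]_3\le2T^{3/2}$. Fatou's lemma gives the inequalities defining $\Omega$. If $T$ is bounded, no cubic mass is lost in the limit.

Now assume (A). The function $1/\operatorname{tr}(\omega-A)^{-1}$ is increasing and strictly concave. Hence $\omega_1+\omega_2-1/g$ is strictly convex in $1/g$, with derivative
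$$\frac1{1+\operatorname{tr}X^2}+\frac1{1+\operatorname{tr}Y^2}-1 .$$
This tends to $1$ as $g\to0$, uniformly in $N$.

When $g$ is large, the eigenvalues of $A$ below $\max\operatorname{supp}\mu_1-\varepsilon$ contribute $O(1/(g\varepsilon))$ to $\operatorname{tr}(1+X)=1$. By Cauchy–Schwarz, the first fraction is then at most $\mu_1(\{\max\operatorname{supp}\mu_1\})$ plus a small error. The same holds for $B$, so the derivative is negative.

Thus $g\asymp1$, and $\omega_1\le a_1+1/g$ gives $1+X\gtrsim1$; likewise for $Y$. Neither $\mu_i$ is a point mass, so $\operatorname{tr}X^2,\operatorname{tr}Y^2\gtrsim1$. Their product is one, so $\sigma\asymp1$. ∎

### 2.2 Subordination on the imaginary axis

Put $f_i(\delta)=1/\operatorname{tr}(L_i+\delta)^{-1}-1-\delta$. Its Nevanlinna representation can be written
$$f_i(\delta)=\sigma_i^2\delta\,(1-h_i(\delta)),\qquad h_i(\delta)=\int\frac{\delta}{t+\delta}\,d\nu_i(t),$$
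where $\nu_i$ is a probability measure on the convex hull of the spectrum of $L_i$. That hull lies in $[c/s,1/\kappa]$. Expanding at zero gives $\sigma^2h_1'(0)=\operatorname{tr}X^3+\sigma^2-\sigma^4$, and symmetrically for $h_2$. Therefore $h=h_1+h_2$ satisfies $h'(0)\asymp s^3/N$.

For $\operatorname{Im}z>0$, consider the equations
$$D_1:=z+f_1(\delta_1)-\delta_2=0,\qquad D_2:=z+f_2(\delta_2)-\delta_1=0.\tag{2.1}$$
They have a unique solution $\delta^*$ in the upper half-plane, which is obtained by iteration [BB07]. If $L_1,L_2$ are made free, the conditional expectation of $(z-H)^{-1}$ onto the algebra of $L_i$ is $(L_i+\delta_i^*)^{-1}$ [Bia98].

Take $z=i\eta$ with $\eta_0\le\eta\le1$. Define $u=u(\eta)>0$, $n$ and $\Psi$ by
$$u\,h(u)=\eta,\qquad n=N\eta u,\qquad\Psi(\delta)=\Big(\frac{D_1}u,\ \frac{\sigma_2D_1+\sigma_1D_2}\eta\Big).$$
The function $h(u)$ increases and $h(u)/u$ decreases. Moreover $h(1/s)\asymp s^2/N$, and $h(u)\gtrsim u$ for bounded $u$. It follows that
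$$\eta\lesssim u\lesssim\sqrt\eta,\quad u(\eta_0)\asymp\frac1s,\quad\frac12\le\frac{d\log u}{d\log\eta}\le1,\quad n\gtrsim(\eta/\eta_0)^{3/2}.\tag{2.2}$$

**Lemma 2.3.** *The points $\delta_i^*$ lie in the closed first quadrant, and $|\delta_i^*|\asymp u$. We have $u^2\operatorname{tr}(L_i+u)^{-3}\lesssim\eta$. There is a constant $c>0$ such that, with $\mathcal B_k=\{\delta:|\delta-\delta^*|\le kcu\}$, the following hold on $\mathcal B_4$:*
$$|t+\delta_i|\asymp t+u\ \ (t\ge0),\qquad u|\nabla\Psi|\lesssim1,\qquad|\Psi|\asymp|\delta-\delta^*|/u .$$

*Proof.* The maps $\delta\mapsto(1/t+1/\delta)^{-1}$ preserve the first quadrant. So do the $f_i$, and hence $\delta_i^*$ lies there. Since $|f_i(\delta)|\le\sigma_i^2|\delta|$ in this quadrant and $|\delta_i^*|\ge\eta$, we get $|\delta_1^*|\asymp|\delta_2^*|$.

Write $h_i$ for $h_i(\delta_i^*)$. The equations (2.1) give
$$\delta_1^*(h_1+h_2-h_1h_2)=z\big(1+\sigma_2^2(1-h_2)\big).$$
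Each $h_i$ lies in the upper half of the disc with diameter $[0,1]$, so $1/h_i-1$ lies in the fourth quadrant. Consequently
$$|h_1+h_2-h_1h_2|\asymp|h_1|+|h_2|\asymp h(|\delta_1^*|).$$
The right side of the previous equation has modulus of order $\eta$, so $|\delta_1^*|\asymp u$.

For small $c$ we have $|t+\delta_i|\asymp t+u$ on $\mathcal B_4$. There, and at $\delta_i=u$, the integral representation gives
$$|f_i'-\sigma_i^2|\lesssim\eta/u,\qquad|f_i''|\lesssim\eta/u^2.$$
Differentiating $\operatorname{tr}(L_i+\delta)^{-1}=1/(1+\delta+f_i)$ twice yields the bound on the trace.

These estimates also show that $\Psi$, as a function of $\delta/u$, has bounded first and second derivatives. Its Jacobian at $\delta^*$ has modulus of order $(u/\eta)|1-f_1'f_2'|$. The Schwarz–Pick inequality $|f_i'|\le\operatorname{Im}f_i/\operatorname{Im}\delta_i$ and (2.1) give $|f_1'f_2'|\le1-\eta/|\delta_1^*|$. The Jacobian is thus bounded below, and we conclude by decreasing $c$. ∎

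### 2.3 Expansion at the edge

**Lemma 2.4.** *Take configurations with $T\to\infty$. Allow a bounded number of coordinates to be changed, keeping them bounded and keeping $1+X,1+Y\ge\kappa$. Suppose that $p\cup q\to\alpha$ and*
$$[p]_1+[q]_1\to-c_0,\qquad[p]_2+[q]_2-2T\to-c_1,\qquad[p]_3+[q]_3\to\gamma+[\alpha]_3 .$$
*Let $\delta_i=v_i/(\sigma_is)$ solve (2.1) at $z=\eta_0\zeta$, with $v_1,v_2$ in a compact set avoiding the points $-1/\alpha_j$. Then $v_2=v_1+o(1)$ and, with $v=v_1$,*
$$\zeta=-c_0+c_1v+\gamma v^2+\sum_j\frac{\alpha_j^3v^2}{1+\alpha_jv}+o(1),\qquad N\eta_0\big(\operatorname{tr}(L_1+\delta_1)^{-1}-1\big)=-v+o(1).$$

*Proof.* With $R=1+X$,
$$\operatorname{tr}(L_1+\delta)^{-1}=\operatorname{tr}R-\delta\operatorname{tr}R^2+\delta^2\operatorname{tr}R^3(1+\delta R)^{-1}.$$
This gives the last formula. Inverting, and using $s^4\gg N$, we obtain
$$\frac{f_1(\delta_1)}\sigma=\frac vs+\frac sN\Big(-[p]_1+([p]_2-T)v-\sum_j\frac{p_j^3v^2}{1+p_jv}-\frac N{s^3}(\sigma^{-1}-\sigma)v^2+o(1)\Big).$$
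Insert this and its analogue for $f_2$ in $\sigma_2D_1+\sigma_1D_2=0$. The terms $v_i/s$ cancel, and the remainders are $O(s/N)$. Then $D_1=0$ gives $v_2-v_1=O(1/T)$, so the terms in $\sigma^{-1}-\sigma$ cancel as well. Finally, $p_j^3/(1+p_jv)-p_j^3=O(p_j^4)$ permits passage to the limit in the sums. ∎

## 3 Comparison of randomly rotated matrices

### 3.1 The resolvent estimate

Let $l_j$ be the diagonal entries of $L_1$, and put
$$\rho_j=\frac1{l_j+u},\quad G(z)=(z-H)^{-1},\quad\mathcal G=L_1GL_1-L_1,\quad\hat m(\zeta)=N\eta_0\big(\operatorname{tr}G(\eta_0\zeta)-1\big).$$
Up to a real constant, $\hat m(\zeta)$ equals $\sum_k(\zeta-\hat\lambda_k)^{-1}$.

**Theorem 3.1.** *Uniformly over configurations, indices, and $z=i\eta$ with $\eta_0\le\eta\le1$, we have $\mathbb E|\mathcal G_{jk}|^4\lesssim u^4$ and*
$$\operatorname{tr}G=\operatorname{tr}(L_1+\delta_1^*)^{-1}+O_{\mathbb P}\Big(\frac un\Big),\qquad G_{jj}=\frac1{l_j+\delta_1^*}+O_{\mathbb P}\Big(\frac{u\rho_j^2}{\sqrt n}\Big).$$
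*The same holds for $L_2$, in its eigenbasis.*

Here $O_{\mathbb P}$ denotes uniform tightness. The proof is in Sections 5 and 6. Since $\operatorname{tr}G-1=\operatorname{tr}(L_1^{-2}\mathcal G)$, we also have
$$\mathbb E|\hat m(iK)|\lesssim s\,u(K\eta_0)\lesssim K\qquad(1\le K\le1/\eta_0).\tag{3.1}$$
In particular, every limit of $(\hat\lambda_k)$ has finitely many points in each bounded interval.

### 3.2 The three moment theorem

A *test functional* is
$$F=\mathbb E\prod_{i\le l}\varphi_i\big(\operatorname{Tr}\theta_i(H/\eta_0)\big),$$
where $\varphi_i,\theta_i$ are smooth with compactly supported derivatives, and $\theta_i$ vanishes near $-\infty$. A suitable factor lies between the indicators of $\{\hat\lambda_k\le t\}$ and $\{\hat\lambda_k\le t+\varepsilon\}$. These functionals therefore control convergence in law.

We regard $F$ as a symmetric function of $p$, with the other data fixed. Everything below applies equally to $q$.

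**Lemma 3.2.** *At any configuration, and for $k\le4$ indices with distinct values $p_{j_1},\dots,p_{j_k}$,*
$$\Big|\sum_{i=1}^k\frac{\partial F/\partial p_{j_i}}{\prod_{l\ne i}(p_{j_i}-p_{j_l})}\Big|\le C_F .$$

*Proof.* Extend $F$ to a conjugation invariant function of the matrix $X$. We have $dH=L_1\,dX\,L_1$ and $d\mathcal G=\mathcal G\,dX\,\mathcal G$. If $\tilde\theta$ is a compactly supported almost analytic extension of $\theta'$, the Helffer–Sjöstrand formula gives
$$d\operatorname{Tr}\theta(H/\eta_0)=-\frac1\pi\int\bar\partial\tilde\theta(\zeta)\operatorname{Tr}\big(\mathcal G(\eta_0\zeta)\,dX\big)\,d^2\zeta .$$
For bounded $\zeta$, the spectral theorem bounds a principal block of $\mathcal G(\eta_0\zeta)$ by $C|\operatorname{Im}\zeta|^{-1}$ times the norm of the same block of $\mathcal G(i\eta_0)$. By Theorem 3.1, all derivatives of $F$ of order at most four in the entries of $X/(\sigma s)$ are bounded.

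It remains to see that the divided difference is such a derivative. Add to $\operatorname{diag}(p)$ real symmetric entries $t_1,\dots,t_{k-1}$ in positions $(j_1,j_2),\dots,(j_{k-1},j_k)$. By invariance, the gradient of $F$ commutes with the resulting matrix.

For small $t$, the $k\times k$ block of the gradient is therefore a polynomial, of degree less than $k$, in the corresponding tridiagonal block. Its $(j_1,j_k)$ entry equals $t_1\cdots t_{k-1}$ times the coefficient of degree $k-1$. As $t\to0$, that coefficient tends to the divided difference in the statement. ∎

**Theorem 3.3.** *Given a configuration and $I\subset\{1,\dots,N\}$, there is a configuration $p'$ with the following properties.*

- *It agrees with $p$ outside $I$ and has the same first three power sums.*
- *Its coordinates in $I$ lie in $[\min_Ip,\max_Ip]$, and at most one of them differs from both $\min_Ip'$ and $\max_Ip'$.*
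- *For every test functional, $|F(p)-F(p')|\le C_F\sum_{j\in I}p_j^4$.*

*Proof.* Consider all $p'$ which satisfy the first property, whose coordinates in $I$ lie in the stated interval, and for which
$$|F(p)-F(p')|\le C_F([p]_4-[p']_4)\quad\text{for all }F.$$
This set is compact and contains $p$. Choose $p'$ in it minimizing $[p']_4$.

Suppose that four coordinates in $I$ satisfy $t_1>t_2\ge t_3>t_4$. Replace them by the roots of $\prod_i(t-t_i)+\varepsilon$. For small $\varepsilon>0$ these roots are real, distinct and contained in $[t_4,t_1]$. The first three power sums do not change, and the fourth decreases by $4\varepsilon$.

The roots move with velocities $-1/\prod_{l\ne i}(t_i-t_l)$. By Lemma 3.2, $F$ changes by at most $C_F\varepsilon$. This contradicts minimality. ∎

We also need a way to create a little third moment.

**Lemma 3.4.** *Take a normalized configuration, and let $p_{j_0}$ be its smallest coordinate. Put $p(t)=b(t)(p+te_{j_0}-t/N)$, with $b(t)>0$ chosen so that $[p(t)]_2=T$. For small $\varepsilon$, the path $0\le t\le\varepsilon$ consists of configurations with constant $\kappa/2$, and $|F(p(\varepsilon))-F(p)|\lesssim C_F\varepsilon$.*

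*Proof.* We have $b^{-2}=1+(2tp_{j_0}+t^2-t^2/N)/T$ and $|p_{j_0}|\lesssim1/s$. This gives the first assertion, and $|b'|\lesssim1/T$.

Since $\sum_j\dot p_j=0$, we may subtract from each $\partial F/\partial p_j$ its value at the smallest coordinate. Lemma 3.2 with $k=2$ then gives
$$|\dot F|\lesssim C_F\sum_j(|p_j(t)|+1/s)|\dot p_j|\lesssim C_F(1+|b'|T)\lesssim C_F.\qquad∎$$

### 3.3 Two solvable models

**Lemma 3.5.** *Suppose that all but a bounded number of the coordinates of $p$ equal $\min p$, and likewise for $q$. If the parameters converge, with $T<\infty$ in the limit, then $(\hat\lambda_k)$ converges to the spectrum of $M(p,q,\sigma)$ formed from the nonzero limits.*

*Proof.* Let $\bar l_i$ be the largest eigenvalue of $L_i$, and let $l_k'$ be the eigenvalues of $L_2$. Both matrices $\bar l_i-L_i$ are nonnegative and of bounded rank.

Pass to the Gram matrix of their weighted eigenvectors. The eigenvalues of $H$, apart from those equal to $1-\bar l_1-\bar l_2\to-1$, are then those of a two-block matrix. Its diagonal blocks are $\operatorname{diag}(1-\bar l_2-l_j)$ and $\operatorname{diag}(1-\bar l_1-l_k')$. Its off-diagonal entries are $\sqrt{(\bar l_1-l_j)(\bar l_2-l_k')}\,U_{jk}$.

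In terms of the limiting parameters,
$$\frac Nsl_j\to\frac T{\sigma p_j},\qquad\frac Ns(\bar l_2-1)\to\frac{[q]_1}\sigma,$$
and symmetrically. The entries $\sqrt NU_{jk}$ converge to independent Gaussians. Indices with limit zero have rescaled diagonal entries tending to $-\infty$, and they decouple. ∎

**Lemma 3.6.** *Take normalized configurations with $T\to\infty$, in which $p$ and $q$ take two values each. Change $r$ eigenvalues, each a copy of the smallest eigenvalue of some $L_i$, into $w_j^N/(\sigma_is)$, where $w_j^N\to w_j\in(-\infty,\infty]$. Then the spectrum of the new $H/\eta_0$ converges to $\mathrm{Ai}_\beta(w_1,\dots,w_r)$.*

*Proof.* **The unperturbed eigenvalues.** Up to a constant, $H=aP+bQ$, where $a,b>0$ and $P,Q$ are projections of ranks $k_i=N\sin^2\phi_i$. The eigenvalues of $X$ are $\sigma\cot\phi_1$ and $-\sigma\tan\phi_1$, and similarly for $Y$.

The tangents are thus bounded, with product at most $(1-\kappa)^2$. Hence $N-k_1-k_2\gtrsim N$. Also $s^3=2N(\cot2\phi_1+\cot2\phi_2)$. It follows that $\min k_i\asymp T^3\to\infty$. The smallest eigenvalue $\ell_i$ of $L_i$ satisfies $\ell_i^2\asymp k_i/N$ and $s\ell_i\to\infty$.

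The nonzero eigenvalues $\tau_1\ge\tau_2\ge\cdots$ of $PQP$ form a Jacobi ensemble. We use the soft edge theorem of Holcomb and Moreno Flores [HM12]. If $\min k_i\to\infty$ and $\liminf(N-\max k_i)/\min k_i>1$, then
$$\frac{T^2}{\prod_i\sin\phi_i\cos\phi_i}(\tau_k-\tau_+)\longrightarrow\mathrm{Ai}_\beta,\qquad\tau_+=\sin^2(\phi_1+\phi_2).$$
Here $\tau_+$ is the edge of the free law of $PQP$. In the rescaled variable $t$, the free counting density is $\pi^{-1}\sqrt{-t}$ to leading order.

The top eigenvalues of $aP+bQ$ are $\Lambda(\tau_k)$, where
$$\Lambda(\tau)=\tfrac{a+b}2+\sqrt{\tfrac{(a-b)^2}4+ab\tau}.$$
The map $\Lambda$ is asymptotically affine on the relevant window, whose width is $o(\tau_+)$. It also relates the two free laws. Lemma 2.4 gives $\zeta=v^2+o(1)$, so the free counting density of $H/\eta_0$ has the same normalization. Therefore $(\hat\lambda_k)\to\mathrm{Ai}_\beta$.

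**The perturbation.** By invariance, the modified eigenvectors may be taken to be independent uniform frames in the ranges of $P$ and $Q$. Multiply them by $\sqrt{\sigma_i}\,\ell_i$, and let $V$ be the resulting $N\times r$ matrix. Put
$$S_N(\zeta)=sV^*G(\eta_0\zeta)V-\operatorname{diag}(s\sigma_i\ell_i).$$
The residue of $S_N$ at $\hat\lambda_k$ is $\xi_k\xi_k^*$, where $\xi_k=\sqrt{s/\eta_0}\,V^*\psi_k$ and $\psi_k$ is the unit eigenvector.

For fixed $k$, the vectors $P\psi_k$ are mutually orthogonal, and
$$\|P\psi_k\|^2=\partial_a\Lambda(\tau_k)\sim\partial_a\Lambda(\tau_+)=\frac{k_1}{N\ell_1^2(1+\sigma^2)} .$$
The last equality is obtained by differentiating $\min(\omega_1+\omega_2-1/g)$ in $a$. The same holds for $Q$. Hence the $\xi_k$ converge to independent standard Gaussian vectors, independent of the eigenvalues.

Conditionally on $P$ and $Q$, the off-diagonal entries of $\sum_k\theta(\hat\lambda_k)\xi_k\xi_k^*$ are centered, with variance $O(\sum_k|\theta(\hat\lambda_k)|^2)$. By (3.1) and $s\,u(K\eta_0)\to cK^{1/2}$ up to bounded factors, the expectation of $\sum_{\hat\lambda_k<-K}\hat\lambda_k^{-2}$ is $O(K^{-1/2})$ in the limit. So the off-diagonal entries of $S_N$ converge to the corresponding random series.

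For the diagonal entries, Theorem 3.1 and Lemma 2.4 show that every limit satisfies
$$S_{jj}(iK)=-\sqrt{iK}+O_{\mathbb P}(K^{-1/4}).$$
The function $-S_{jj}$ is a Nevanlinna function, so it is determined by its poles, its residues and this asymptotic. Thus $S_N$ converges to a limit $S$ whose law depends only on $r$ and $\beta$. In a Skorokhod coupling, the convergence is locally uniform away from the poles.

Let $n_-$ count negative eigenvalues. By Schur complements, the number of perturbed eigenvalues above $t$ is
$$\#\{k:\hat\lambda_k>t\}+n_-\big(\Theta_N-S_N(t)\big)-d_N .$$
Here $\Theta_N$ is diagonal with entries $(1/w_j^N-1/(s\sigma_i\ell_i))^{-1}$, and $d_N$ counts the eigenvalues of $L_1,L_2$ that were increased. We ignore eigenvalues left unchanged.

If $w_j=\infty$, the corresponding entry tends to infinity in modulus and drops out, together with its contribution to $d_N$. Keeping only the finite $w_j$, the limiting count is
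$$\#\{k:\hat\lambda_k>t\}+n_-\big(\operatorname{diag}(w_j)-S(t)\big).\tag{3.2}$$

The same argument applies to the spiked matrix $\Gamma_N/\sqrt N$, with $S_N=N^{1/3}(V^*GV-1)$ and $V$ a uniform frame. The only input needed is the local law $\mathbb E|\operatorname{tr}G-m_{sc}|^2\lesssim(N\eta)^{-2}$ of [BMP22]. Hence (3.2) is the counting function of $\mathrm{Ai}_\beta(w_1,\dots,w_r)$. ∎

Formula (3.2) also shows that this law is continuous in $w$. If $r\ge1$, its largest point lies strictly above that of the underlying Airy process.

## 4 Consequences for the eigenvalues

### 4.1 Convergence in Theorem 1.3

Consider normalized configurations converging to $(p,q,T,\sigma)\in\Omega$, and fix a small $\varepsilon>0$. Call an index a *spike* if its limiting coordinate exceeds $\varepsilon$.

Apply Lemma 3.4, and then Theorem 3.3 with $I$ the set of indices that are not spikes. Do this for both $p$ and $q$. By Lemma 2.2, each test functional changes by $O(\varepsilon)+o(1)$. We claim that the modified spectra converge to a law depending only on $\varepsilon$ and on the limit point.

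**The case $T<\infty$.** The spikes converge to $bp_j$, where $b=(1+\varepsilon^2/T)^{-1/2}$. The sums of squares and cubes over $I$ converge to numbers $t_2,t_3$ determined by $\varepsilon$ and the limit point, with $t_3\ge b^3\varepsilon^3$.

If the largest value $t$ in $I$ has multiplicity $k$, then $kt^2\le t_2+o(1)$ and $(k+1)t^3\ge t_3-o(1)$. So $k$ is bounded, and the smallest value is $O(1/N)$.

Any limit of the remaining coordinates has the form $(t,\dots,t,yt)$, with $k\ge1$ copies of $t$ and $0\le y<1$. It is unique, because
$$t_3^2/t_2^3=(k+y^3)^2/(k+y^2)^3$$
is strictly decreasing in $k+y$. The same holds for $q$, and Lemma 3.5 proves the claim.

**The case $T=\infty$.** Let $\alpha$ list the terms of $p\cup q$ that exceed $\varepsilon$, and set $\gamma=1+2\varepsilon^3-[\alpha]_3>0$. The spikes converge to $\alpha$.

The coordinates in $I$ have square sum $T-O(1)$, bounded sum, and are bounded below by $-C/s$. Their positive part therefore has square sum $\gtrsim T$. Since their cubes are bounded, the largest value in $I$ is $O(1/T)$.

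Replace the spikes and the intermediate coordinate by this largest value, on each side. This gives a matrix $H^0$ built from two matrices with two eigenvalues each. For $H^0$, Lemma 2.4 reads
$$\zeta=\gamma v^2+[\alpha]_2v-[\alpha]_1+o(1).$$
The minimizer defining its edge thus corresponds to $v\to v_0=-[\alpha]_2/(2\gamma)$. The edge, divided by $\eta_0$, tends to $-[\alpha]_1-[\alpha]_2^2/(4\gamma)$.

Form the normalized configuration of $H^0$ at this minimizer. This replaces $L_i$ by $g(L_i+\delta_i)$, with $g\to1$ and $\sigma_is\delta_i\to v_0$. All eigenvalues of $1+X$ and $1+Y$ are multiplied by $1+o(1)$. The new parameters therefore satisfy $\sigma'\sim\sigma$ and $s'\sim\gamma^{1/3}s$.

Restoring a spike produces an eigenvalue $(w_j+o(1))/(\sigma_is')$, with $w_j=\gamma^{1/3}(1/\alpha_j+v_0)$. Restoring an intermediate coordinate corresponds to $w=\infty$. By Lemma 3.6, the limit is (1.2) with the present $\alpha$ and $\gamma$. The claim follows.

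**Conclusion.** Letting $\varepsilon\to0$ shows that $(\hat\lambda_k)$ converges to a law $\mathcal M_\beta(p,q,T,\sigma)$ that depends only on the limit point.

Each finite point is a limit of configurations as in Lemma 3.5, with $\kappa$ depending only on $\sigma$. At such a point, $\mathcal M_\beta$ is the law of the spectrum of $M(p,q,\sigma)$. A diagonal argument now shows that every point of $\Omega$ is attained and that $\mathcal M_\beta$ is continuous.

For $T=\infty$, the law depends only on $p\cup q$, and we call it $\mathcal L_\beta(p\cup q)$. It is continuous on $\nabla$, and letting $\varepsilon\to0$ gives (1.2).

### 4.2 Proof of Theorem 1.2

Let $\alpha$ be finite with $[\alpha]_3=1$, and put $c=[\alpha]_2$. We show that $\mathcal M_\beta(\alpha,0,T,\sigma)$ is the law of the spectrum of $M(\alpha)$ for every $T\ge c$. Below, $\alpha^{-1}$ stands for $\operatorname{diag}(1/\alpha_j)$.

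First let $T=c$, and let $q$ consist of $k$ copies of $\varepsilon=\sqrt{T/k}$. The second diagonal block of $t-M(\alpha,q,\sigma)$ is positive for large $k$. With $t'=t/(\sigma+\sigma^{-1})$, its Schur complement is proportional to
$$t'+\sigma^{-1}(T\alpha^{-1}+k\varepsilon)-\frac{T\,ZZ^*}{t'+\sigma(T/\varepsilon+[\alpha]_1)} .$$
Since $(ZZ^*-k)/\sqrt k$ converges to a GOE or GUE matrix, this converges in law to $\sigma^{-1}(t-M(\alpha))$, jointly in $t$. Continuity of $\mathcal M_\beta$ settles this case.

For $c<T<\infty$, append to $\alpha$ $k$ copies of $\varepsilon=\sqrt{(T-c)/k}$, and apply the first case. The large block of $t-M$ is positive with high probability. For its inverse $R$, the semicircle law gives
$$T\operatorname{Tr}R=k\varepsilon-\frac{T-c}c(t+[\alpha]_1)+o_{\mathbb P}(1),\qquad T^2\operatorname{Tr}R^2\to\frac{T(T-c)}c .$$
The central limit theorem for Gaussian quadratic forms shows that the Schur complement converges to
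$$\frac Tc(t+[\alpha]_1)+T\alpha^{-1}-\frac T{\sqrt c}\Gamma=\frac Tc\,(t-M(\alpha)).$$

Letting $T\to\infty$ proves that $\mathcal L_\beta$ extends $M$, which is Theorem 1.2. By density and symmetry, $\mathcal M_\beta=\mathcal L_\beta(p\cup q)$ whenever $p=0$ or $q=0$. ∎

### 4.3 End of the proof of Theorem 1.3

It remains to show that the largest point is finite.

**No mass at $+\infty$.** By density, it suffices to bound the largest eigenvalue at finite points, uniformly in probability. A diagonal congruence reduces this to $\sigma=1$. Put $\Delta(p,q)=-\frac12M(p,q,1)$.

Fix $k\ge3$. For $v>0$, let $p'$ consist of the numbers $p_j/(1+vp_j)$ and $k$ copies of $1/v$. Define $q'$ likewise.

At $v=1$, both $[p']_2$ and $[q']_2$ exceed $T$. At $v=3\sqrt k$, their sum is at most $2T+\frac29-\frac v{1+v}<2T$. We can therefore choose $v\in[1,3\sqrt k]$ with $[p']_2[q']_2=T^2$. Then
$$\frac T{p_j'}+[q']_1=\frac T{p_j}+[q]_1+\sum_l\frac{q_l^3v^2}{1+vq_l}+\frac kv\le\frac T{p_j}+[q]_1+10k,$$
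and symmetrically.

Let $\Delta'$ be given by the formula for $\Delta$, with $p',q'$ and the same $T$. The inequality shows that $\Delta(p,q)+10k$ dominates a principal submatrix of $\Delta'$. With $t^4=[q']_2/[p']_2$, the matrix $\Delta'$ is congruent to $\Delta(tp',q'/t)$. Both $t$ and the cubic sum of $(tp',q'/t)$ lie between positive constants depending only on $k$.

After normalization, all coordinates of this new point are at most $k^{-1/3}$, because the largest one on each side is repeated $k$ times. As $k\to\infty$, the point thus tends to $(0,0,\infty,1)$, uniformly in $(p,q,T)$. By continuity, the law of its largest eigenvalue approaches the Tracy–Widom law. Fixing $k$ large gives the uniform bound.

**No mass at $-\infty$.** The case $p=q=0$ is the Airy process, so assume $p_1>0$. Then $sl_1\asymp1$. By Theorem 3.1, the functions $G_{11}(\eta_0\zeta)/s$ are tight.

Let $S$ be a limit, taken jointly with the eigenvalues. Theorem 3.1 and Lemma 2.3 give $|G_{11}|\asymp\rho_1$ at $\zeta=iK$, with probability tending to one as $K\to\infty$. By (2.2), $S(iK)$ is then nonzero and $O(K^{-1/2})$.

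If there were no finite limiting eigenvalue, $-S$ would be an entire Nevanlinna function, hence affine. These bounds exclude that. ∎

### 4.4 Proof of Theorem 1.1

By Lemma 2.2, condition 1 is equivalent to $p_1,q_1\to0$, which forces $T\to\infty$. So 1 implies 2, and 2 implies 3.

Assume 3, and pass to a subsequence along which the parameters converge. We must show that $\alpha=p\cup q$ vanishes. The limit of $(\hat\lambda_k)$ is locally finite and has a finite largest point. By convergence of types, it is a nondegenerate affine image of $\mathrm{Ai}_\beta$.

Put $\gamma=1-[\alpha]_3$. Suppose that $T<\infty$, or that $\gamma=0$ and $[\alpha]_2<\infty$. The limit is then approximated by Gaussian matrices with bounded variances, so its largest point is sub-Gaussian. The Tracy–Widom law is not.

Hence $T=\infty$, and $\gamma>0$ or $[\alpha]_2=\infty$. By Theorem 3.1 and Lemma 2.4, any limit of $\hat m$ satisfies $\hat m(iK)=-v+O_{\mathbb P}(1/K)$, where $v$ lies in the first quadrant and
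$$iK=\gamma v^2+\sum_j\frac{\alpha_j^3v^2}{1+\alpha_jv}.\tag{4.1}$$
In the present case $v=o(K)$. The same estimate with $\alpha=0$ describes the Airy process.

Two Nevanlinna functions with the same measure and sublinear growth differ by a real constant. Therefore
$$v=a\sqrt{iK-\zeta_0}+c+O(1/K)$$
for some real $a,c,\zeta_0$. The constant $c$ is deterministic because $v$ is. Thus the right side of (4.1) equals a quadratic polynomial in $v$ up to $O(1/v)$.

The numbers $\alpha_jv/(1+\alpha_jv)$ have nonnegative real part, and tend to $1$ when $\alpha_j>0$. Expand (4.1) at infinity one order at a time, and apply Fatou's lemma at each order. This shows first that $[\alpha]_2<\infty$, then that $[\alpha]_1<\infty$, and finally that $\alpha$ has finitely many nonzero terms.

In particular $\gamma>0$, and the polynomial is $\gamma v^2+[\alpha]_2v-[\alpha]_1$. This identifies the affine map with the one in (1.2). So $\mathrm{Ai}_\beta(w_1,\dots,w_r)$ has the law of $\mathrm{Ai}_\beta$. By the remark after Lemma 3.6, this forces $r=0$. ∎

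### 4.5 Proof of Corollary 1.4

Each spike adds $1/(v+w_j)$ to the expansion of Lemma 2.4, which becomes
$$\zeta(v)=v^2+\sum_j\frac1{v+w_j}+o(1).$$
The new edge corresponds to the solution $v_*>-\min w_j$ of $2v_*=\sum_j(v_*+w_j)^{-2}$.

The parameter $s$ is asymptotically multiplied by $t$, where $t^3=1+\sum_j(v_*+w_j)^{-3}$. The new limit point has $T=\infty$, $\alpha_j=1/(t(v_*+w_j))$ and $\gamma=t^{-3}$. Substitution in (1.2) gives $t^{-1}(\mathrm{Ai}_\beta(w)-\zeta(v_*))$. Returning to the old normalization proves the result. ∎

## 5 Proof of Theorem 3.1

Here $\beta=2$. Put $m=\operatorname{tr}G$, and define the random subordination functions
$$\delta_i=\frac{1-\operatorname{tr}L_iG}m.$$
Then $1/m=1+\delta_1+\delta_2-z$. With $R_i=(L_i+\delta_i)^{-1}$, it follows that
$$D_i(\delta)=\frac{\operatorname{tr}(G-R_i)}{m\operatorname{tr}R_i}.\tag{5.1}$$
On $\{\delta\in\mathcal B_4\}$, we have $|m|\asymp|\operatorname{tr}R_i|\asymp1$ and $|\operatorname{Im}m|\lesssim u$. Note also that $1\lesssim\rho_j\le1/u$.

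For a set $J$ of one or two indices, define $J\times J$ matrices by
$$W_{jk}=\frac{G_{jk}-\rho_j\mathbf 1_{j=k}}{u\rho_j\rho_k},\qquad W^\circ_{jk}=\frac{(R_1)_{jk}-\rho_j\mathbf 1_{j=k}}{u\rho_j\rho_k}.$$
Let $\mathsf W=1+\|W\|$, with the Hilbert–Schmidt norm. The matrix $W^\circ$ is bounded on $\mathcal B_4$, and $|\mathcal G_{jk}|\le u\mathsf W$ always holds. The same definitions and estimates apply in the eigenbasis of $L_2$.

### 5.1 Integration by parts

**Lemma 5.1.** *For $j,k\in J$, and any smooth $\Phi(\delta,W)$ supported in $\{\delta\in\mathcal B_4\}$,*
$$\big|\mathbb E[\Phi\,(W-W^\circ)_{jk}]\big|\lesssim\mathbb E\Big[u\rho_j\mathsf W\Big(\frac{|\Phi|}n+\frac{u|\nabla_\delta\Phi|}{n^2}\Big)+\frac{\mathsf W^2|\nabla_W\Phi|}n\Big].$$

*Proof.* Let $\partial_\Xi$ be the derivative along $U\mapsto e^{t\Xi}U$ for skew-Hermitian $\Xi$, extended complex linearly. It has zero expectation, and $\partial_\Xi G=-G[\Xi,L_2]G$. The same formula holds for $G^*$.

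We use repeatedly that $L_2G=1-(z-1+L_1)G$. With $e_{aj}$ the matrix units, it gives
$$\sum_a\partial_{e_{aj}}G_{ak}=Nm\big((l_j+\delta_1)G_{jk}-\mathbf 1_{j=k}\big).\tag{5.2}$$
Set $c_j=1/(m\rho_j(l_j+\delta_1))$. This is a function of $\delta$ with $|c_j|+u|\nabla c_j|\lesssim1$. Integration by parts yields
$$\mathbb E[\Phi\,(W-W^\circ)_{jk}]=-\frac1{Nu\rho_k}\mathbb E[\partial_\Xi(c_j\Phi)],\qquad\Xi=Ge_ke_j^*,$$
where $\Xi$ is not differentiated.

For $a\in J$, the Ward identity gives $\|Ge_a\|^2=\|G^*e_a\|^2\le u\rho_a^2\mathsf W/\eta$. For $a,b\in J$,
$$\partial_\Xi G_{ab}=-(G^2)_{ak}(L_2G)_{jb}+(GL_2G)_{ak}G_{jb},$$
and $|G_{jb}|+|(L_2G)_{jb}|\lesssim\rho_b\mathsf W$. Hence $|\partial_\Xi W|\lesssim\rho_k\mathsf W^2/\eta$.

For $C\in\{1,L_1\}$,
$$N\partial_\Xi\operatorname{tr}(CG)=(GCGL_2G)_{jk}-(CG^2)_{jk}+(z-1+l_j)(GCG^2)_{jk}.$$
Since $C$ is diagonal and $\|G\|\le1/\eta$, we obtain $|\partial_\Xi\delta|\lesssim u\rho_j\rho_k\mathsf W/(N\eta^2)$. Complex conjugates obey the same bounds. The chain rule and $n\gtrsim1$ conclude the proof. ∎

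Apply the lemma with $J=\{j\}$, and sum over $j$ with weights $u\rho_j^2/N$. By (5.1) and the trace bound of Lemma 2.3, every smooth $\Phi(\delta)$ supported in $\mathcal B_4$ satisfies
$$|\mathbb E[\Phi\,\Psi]|\lesssim\max_J\mathbb E\Big[\mathsf W\Big(\frac{|\Phi|}n+\frac{u|\nabla\Phi|}{n^2}\Big)\Big].\tag{5.3}$$
Here and below, maxima include both eigenbases.

### 5.2 Induction on scales

On $\mathcal B_4$ we have $|\partial_\eta\delta|\lesssim\operatorname{tr}G^*G\lesssim u/\eta$. The Schwarz–Pick inequality gives the same bound for $\delta^*$. So there is a constant $\vartheta<1$ with the following property: if $\delta\in\mathcal B_1$ at height $\eta$, then $\delta\in\mathcal B_2$ at all heights in $[\vartheta\eta,\eta]$.

The Ward identity and (2.2) also give $|\eta\,\partial_\eta W|\lesssim\mathsf W$. Hence, deterministically,
$$\mathsf W(\eta)\le(\eta'/\eta)^{C_0}\mathsf W(\eta')\qquad(\eta\le\eta').\tag{5.4}$$

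Let $K$ be a large constant, to be chosen. Let $\mathsf M<\infty$ be the maximum of $\mathbb E\mathsf W^4$ over all $J$ and all heights $\vartheta^l\ge K\eta_0$. We prove two estimates at each of these heights, valid for every $d$:
$$\mathbb E[\mathsf W^4;\ \delta\in\mathcal B_3,\ \mathsf W\ge C_1]\le C_dn^{-d}\mathsf M,\tag{5.5}$$
$$\mathbb P(\delta\in\mathcal B_2\setminus\mathcal B_1)\le C_dn^{-d}\mathsf M.\tag{5.6}$$

For (5.5), take smooth cutoffs $\chi_0,\dots,\chi_d$ in $(\delta/u,\|W\|)$, each equal to one on the support of the previous one. Choose $\chi_0=1$ on the event in (5.5). If $C_1$ is large, all of them can be supported where $\delta\in\mathcal B_4$ and $\|W\|\ge1+2\|W^\circ\|$, and be independent of $W$ for large $\|W\|$.

Apply Lemma 5.1 to $\Phi=\chi_i\|W\|^2\overline{W_{jk}}$ and sum over $j,k\in J$. We get
$$\mathbb E[\chi_i\|W\|^4]\le\frac{C_d}n\mathbb E[\chi_{i+1}\|W\|^4],$$
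and iteration proves (5.5).

For (5.6), take nested cutoffs in $\delta/u$, equal to one on the shell and supported in $\mathcal B_3\setminus\mathcal B_{1/2}$. There $|\Psi|\asymp1$ by Lemma 2.3. Apply (5.3) to the components of $\Phi=\chi_i\overline\Psi/|\Psi|^2$, and use (5.5). This gives
$$\mathbb E\chi_i\le\frac{C_d}n\mathbb E\chi_{i+1}+C_dn^{-d}\mathsf M,$$
and iteration proves (5.6).

Let $\mathcal E_l$ be the event that $\delta\in\mathcal B_1$ and $\mathsf W\le C_1$ at height $\vartheta^l$, for a given $J$. At height one, $\mathsf W$ is deterministically bounded, and we take $C_1$ above that bound.

Asymptotic freeness holds uniformly over bounded matrices [CDG22, Theorem 3.3]. Together with polynomial approximation of the resolvent and concentration of Haar measure [MM13], it gives $\mathbb P(\mathcal E_0^c)\le Ce^{-cN}$. By (5.5), (5.6) and the choice of $\vartheta$,
$$\mathbb P(\mathcal E_{l-1}\setminus\mathcal E_l)\le C_d\,n(\vartheta^l)^{-d}\mathsf M .$$

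Decompose according to the first height at which $\mathcal E_l$ fails. By (5.4) and (2.2),
$$\mathsf M\le C+C_d\mathsf M\sum_{\vartheta^l\ge K\eta_0}(\vartheta^l/\eta_0)^{4C_0-3d/2}.$$
Choose $d$ large, and then $K$ large. This gives $\mathsf M\lesssim1$. By (5.4), $\mathbb E\mathsf W^4\lesssim1$ at every height in $[\eta_0,1]$, which is the first assertion of the theorem. We have also shown that $\mathbb P(\delta\notin\mathcal B_2)\lesssim1/n$.

Finally, let $\chi$ be a cutoff equal to one on $\mathcal B_2$ and supported in $\mathcal B_3$. Taking $\Phi=\chi^2\overline\Psi$ in (5.3) gives
$$\|\chi\Psi\|_2^2\lesssim n^{-1}\|\chi\Psi\|_2+n^{-2}.$$
Hence $\|\chi(\delta-\delta^*)\|_2\lesssim u/n$. Taking $\Phi=\chi^2\overline{(W-W^\circ)_{jj}}$ in Lemma 5.1 gives $\|\chi(W-W^\circ)_{jj}\|_2^2\lesssim1/n$.

These two bounds prove the remaining assertions when $n$ is large. For bounded $n$, they follow from $\mathbb E\mathsf W^4\lesssim1$. ∎

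## 6 The orthogonal case

Sections 2–4 were written for both values of $\beta$, with real symmetric directions of differentiation in Lemma 3.2 when $\beta=1$. Two points of Section 5 need to be checked.

First, consider Lemma 5.1. Keep the formula $\partial_\Xi G=-G[\Xi,L_2]G$. Only $\partial_{\Xi-\Xi^{\mathsf T}}$ now has zero expectation. Since $G$ is symmetric, $\partial_{\Xi^{\mathsf T}}G=-(\partial_\Xi G)^{\mathsf T}$, so all derivative bounds remain valid. Using these antisymmetric directions in (5.2) leaves the additional term
$$\sum_a\partial_{e_{ja}}G_{ak}=G_{jk}-(z-1+l_j)(G^2)_{jk}-(GL_2G)_{jk}=O\big(u\rho_j\rho_k\mathsf W/\eta\big).$$
After multiplication by $c_j\Phi/(Nu\rho_k)$, it is $O(u\rho_j\mathsf W|\Phi|/n)$. This term is already allowed in Lemma 5.1.

Second, consider the estimate at height one. Since $Y$ is diagonal, we may take $U$ in $SO(N)$ without changing the law of $L_2$. Concentration holds on this group [MM13], and uniform asymptotic freeness is [CDG22, Theorem 6.1].

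The rest of Section 5 is unchanged. This proves Theorem 3.1, and hence all the results of the introduction, for $\beta=1$. ∎
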